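\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem0}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ord}{ord}

\title[Spectrum and topology of surface singularities]{The spectrum of a surface singularity is not determined by its embedded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct arbitrarily many isolated surface singularities in $\CC^3$ with the same embedded topological type and pairwise different spectra. The difference comes from holomorphic $2$-forms on cyclic quotients of products of curves in the semistable reduction. Together with a theorem of N\'emethi, this decides for which $(p,q)$ the equivariant Hodge numbers $h^{p,q}_\lambda$ of a surface singularity in $\CC^3$ are topological invariants.
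\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper asks how much of the mixed Hodge structure of an isolated hypersurface singularity can be read from its topology. The discrete part of that structure consists of Steenbrink's equivariant Hodge numbers $h^{p,q}_\lambda$, and forgetting the weights gives the \emph{spectrum}~\cite{St}.

For plane curves these numbers are topological. In every dimension the spectrum is constant in $\mu$-constant families~\cite{Va}, and N\'emethi~\cite{Ne} proved that the real Seifert form determines the spectral pairs modulo~$2$; see also~\cite{BNR}. In four or more variables the integral Seifert form classifies the embedded topology~\cite{Du,Ka}, so questions of invariance become algebraic. In this range even the multiplicity has recently been announced not to be topological~\cite{O1}.

Surfaces in $\CC^3$ are more rigid. The Seifert form does not classify them~\cite{Ar}, and the link remembers the resolution graph~\cite{Neu}. The embedded topology determines the geometric genus. Among weighted homogeneous surfaces it determines the weights~\cite{Sa}, hence the spectrum. For an arbitrary surface, N\'emethi's theorem recovers all the numbers $h^{p,q}_\lambda$ except $h^{2,0}_\lambda$ and $h^{0,2}_\lambda$, and it recovers their sum. To our knowledge it has remained undecided whether the full embedded topological type separates these two. We show that it does not (Theorems~\ref{thm:top} and~\ref{thm:sp}).

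\begin{theorem0}\label{thm:main}
For every $r\geq1$ there are polynomials $f^{(0)},\dots,f^{(r)}\in\CC[x,y,z]$ with an isolated singularity at the origin such that:
\begin{itemize}
\item the germs of pairs $(\CC^3,\{f^{(i)}=0\})$ are all homeomorphic, and so are their Milnor open books;
\item for some $\alpha\in(0,1)$ and some integer $c_0$, the multiplicity of $\alpha$ in the spectrum of $f^{(i)}$ is $c_0+i$.
\end{itemize}
\end{theorem0}

Our starting point is the work of Artal, Cogolludo and Mart\'in-Morales~\cite{ACM}. They compute $H^1$ for quotients of products of curves that occur in the semistable reduction of L\^e--Yomdin singularities. We use $H^{2,0}$ of surfaces of the same kind.

Take two cyclic quotients of a product $C_0\times\Gamma$, with mutually inverse actions on $C_0$. Their holomorphic $2$-forms together detect the Hodge structure of $\Gamma$. Their contributions to the Seifert form are opposite, and the sum is hyperbolic. The task is to change $\Gamma$ without changing the link. For this we use a non-reduced tangent cone, which allows the same piece of the link to be created at two different stages of the resolution.

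Exchanging local pieces to get equal invariants is an idea used for curves in~\cite{SSS,DM}. Cutting the Milnor fibration around singular curves goes back to the theory of series of singularities~\cite{Si}. The homeomorphisms come from theorems of Boyer~\cite{Bo} and Orson--Powell~\cite{OP}.

Section~\ref{sec:tools} collects the general tools. The polynomials are defined in section~\ref{sec:family}, and their local Seifert forms are computed in section~\ref{sec:local}. Theorem~\ref{thm:main} is proved in section~\ref{sec:main}, and section~\ref{sec:app} gives applications. An appendix contains two algebraic lemmas.

\section{Seifert forms and Hodge numbers}\label{sec:tools}

In this section $f:(\CC^3,0)\to(\CC,0)$ has an isolated critical point. Homology is integral unless stated otherwise.

\subsection{A criterion for topological equivalence}
Let $K\subset S^5$ be the link and $F$ a closed page of the Milnor open book. Then $F$ is simply connected and spin, and $K=\partial F$ is connected~\cite{Mi}. The Seifert form $S(x,y)=\lk(x^+,y)$ on $H_2(F)$ is unimodular. The monodromy $\varphi$ and the intersection form satisfy
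\begin{equation}\label{eq:S}
S(x,y)=-S(y,\varphi x),\qquad x\cdot y=\pm S(x,(1-\varphi)y),
\end{equation}
with a universal sign. Thus $\varphi$ and the intersection form determine $S(x,y)$ whenever $x$ or $y$ lies in the image of $1-\varphi$.

Define $\beta:H_2(F)\to H_1(K)$ by $\beta(x)=[c\cap K]$, where $c$ is a $3$-chain in $S^5$ bounding $x^+$. The relative cycle $c\cap F$ is dual to $S(x,\cdot)$. So, up to sign, $\beta$ is the adjoint of $S$ followed by the boundary map $H_2(F)^*=H_2(F,K)\to H_1(K)$, and
\begin{equation}\label{eq:beta}
S(x,y)=\pm\beta(x)\cdot y\qquad\text{for }y\in H_2(K).
\end{equation}

\begin{prop}\label{prop:criterion}
Let $f,f'$ be two such germs. Suppose that $\gamma:K\to K'$ is a diffeomorphism preserving the orientations and the spin structures induced by the pages. Suppose that $A:H_2(F)\to H_2(F')$ is an isometry of Seifert forms with $\beta'A=\gamma_*\beta$. Then the two open books are homeomorphic, and so are the two embedded germs.
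\end{prop}

\begin{proof}
By Boyer's theorem~\cite[Theorem 0.7, Proposition 0.8]{Bo}, a spin-preserving $\gamma$ and an isometry $A$ of intersection forms are induced by a homeomorphism $F\to F'$, provided that $(\gamma_*,A,(A^*)^{-1},\gamma_*)$ is a morphism from
\[
0\to H_2(K)\to H_2(F)\to H_2(F)^*\to H_1(K)\to0
\]
to the sequence for $F'$. The middle and right squares commute by hypothesis. For $y\in H_2(K)$, \eqref{eq:beta} gives $S'(Ax,\gamma_*y)=S(x,y)=S'(Ax,Ay)$ for all $x$. Hence the left square commutes too.

Identify $F$ with $F'$ by this homeomorphism. The two geometric monodromies have the same variation $H_2(F,K)\to H_2(F)$, since the Seifert form determines it. On a compact simply connected $4$-manifold with connected boundary, boundary-fixing homeomorphisms with equal variations are isotopic relative to the boundary~\cite[Theorem A]{OP}. So the open books are homeomorphic. The statement on germs follows from the conic structure.
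\end{proof}

\subsection{Splitting the Seifert form}

\begin{lemma}\label{lem:split}
Let $U_1,\dots,U_k\subset S^5$ be disjoint copies of $S^1\times B^4$ with boundaries transverse to $F$ and $K$. Let $U_0$ be the closure of their complement. Assume that $H_1(F\cap\partial U_i)\to H_1(F\cap U_i)$ is injective for $i\geq1$. Then there is an orthogonal decomposition
\[
(H_2(F),S)=T(U_0)\oplus\dots\oplus T(U_k),
\]
where $T(U_i)$ is $H_2(F\cap U_i)$ modulo the radical of $\lk(x^+,y)$. On $T(U_i)$ the map $\beta$ can be computed with chains in $U_i$.
\end{lemma}

\begin{proof}
We have $H_2(U_i)=0$ for all $i$, by Alexander duality if $i=0$. Thus a $2$-cycle in $U_i$ bounds in $U_i$. This gives the last claim and the orthogonality of different pieces. By Mayer--Vietoris, $\bigoplus H_2(F\cap U_i)\to H_2(F)$ is onto. Since $S$ is non-degenerate, its kernel is the sum of the radicals.
\end{proof}

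\subsection{Hodge numbers}\label{sec:hodge}
We place the spectrum in $(0,3)$. For $0<\alpha<1$ and $\lambda=\exp(2\pi i\alpha)$, the multiplicity of $\alpha$ is
\begin{equation}\label{eq:mult}
h^{2,0}_\lambda+h^{2,1}_\lambda+h^{2,2}_\lambda .
\end{equation}
By~\cite{Ne}, the real Seifert form determines the sum of the $h^{p,q}_\lambda$ with $\lambda$, $p+q$ and $p\bmod2$ fixed. As $0\leq p,q\leq2$, it determines the last two terms of~\eqref{eq:mult}.

Let $E$ be a prime divisor over the origin, and put $N_E=\ord_Ef$. In the normal bundle of $E$, consider the locus where the initial form of $f$ equals $1$. Let $\tilde E$ be a smooth projective model of it. Multiplication by $\exp(2\pi i/N_E)$ in the normal bundle acts on $H^{2,0}(\tilde E)$. The $(2,0)$-part of the formula for the Milnor fiber in terms of an embedded resolution~\cite{St,DL} is
\begin{equation}\label{eq:h20}
h^{2,0}_\lambda=\sum_E\dim H^{2,0}(\tilde E)_\lambda ,
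\end{equation}
where $E$ runs over the exceptional components.

Suppose that $E$ is exceptional over a model on which $f$ has normal crossings near the center of $E$. Then the initial form is a monomial in the normal directions of the last center blown up. So $\tilde E$ is ruled and contributes nothing. We may therefore sum in~\eqref{eq:h20} over all divisors over the origin, and find the non-zero terms by resolving locally.

\section{A family of surface singularities}\label{sec:family}

\subsection{Definition}
Fix
\begin{gather*}
g_1=a^5+b^7,\qquad g_2=a^3+b^{13},\qquad (n_1,n_2,n_3,n_4)=(11,23,17,17),\\
\kappa=3\cdot5\cdot7\cdot13,\qquad \nu=11\cdot17\cdot23\cdot\kappa,\qquad \kappa_j=\nu/n_j .
\end{gather*}
Both cusps have Milnor number $24$, and $n_1+n_2=n_3+n_4=34$. A \emph{label} is one of the four pairs $(g,\theta)$ with $g=a^p+b^q\in\{g_1,g_2\}$ and $\theta\in\{1,pq-1\}$. Jets of forms in $x,y,z$ are taken in the chart $(X,Y)=(x/z,y/z)$ of $\PP^2$.

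Fix $r\geq1$. Choose $e$ so large that forms of degree $e$ can be prescribed modulo $\fm_P^{30}$ at any $280r+2$ distinct points $P$. We make the following choices in order.

\smallskip
\emph{The curves.} Choose $8r$ points of the chart, called \emph{lower points}, and group them into $r$ \emph{packets}. In each packet, assign one point of each label to a curve $C$ and one point of each label to a curve $C'$. These curves are defined by forms $G,G'$ of degree $e$, general among those congruent to $g(X-X_P,Y-Y_P)$ modulo $\fm_P^{30}$ at each of their assigned points $P$.

By Bertini's theorem, $C+C'+\{z=0\}$ has normal crossings elsewhere, and each lower point lies on only one of these curves. Both $C$ and $C'$ are irreducible, since their singularities are unibranch. Write $(G_j,C_j)=(G,C)$ for $j=1,2$ and $(G_j,C_j)=(G',C')$ for $j=3,4$. Choose general forms $A_1,\dots,A_4$ of degree $e+\kappa$.

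\smallskip
\emph{The upper points.} For each $j$ and each lower point $P\in C_j$, choose $n_j$ general points of $C_j$. They are the \emph{upper points attached to} $(P,j)$, and they inherit the label of $P$. There are now $280r$ marked points. For each of them choose a form $R_P$ of degree $e$ that is $1$ modulo $\fm_P^{30}$ and $0$ modulo $\fm_{P'}^{30}$ at every other marked point $P'$.

\smallskip
\emph{The covers.} Put $m_j=e+\kappa+\kappa_j$. For $1\leq i\leq n_j$ choose forms $H_{j,i}$ of degree $im_j$, general subject to
\[
P_j:=\omega^{n_j}+\sum_iH_{j,i}(X,Y,1)\,\omega^{n_j-i}\equiv\omega^{n_j}+\omega^p+(X-X_Q)^q\pmod{\fm_Q^{30}}
\]
at every upper point $Q$ with index $j$. The curve $Z_j=\{G_j=P_j=0\}\subset\CC^3_{X,Y,\omega}$ is irreducible by Bertini's theorem. Over each lower point, $P_j$ has simple roots.

\smallskip
\emph{The degrees.} Choose a large prime $N_1$, and put
\[
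d=N_1-34\kappa,\qquad N_2=N_1+\nu .
\]
We require $N_1>\nu$ and $d>68e$, and that $d$ exceed the constant in the proof of Lemma~\ref{lem:model}. Note that $d$ is prime to $34\kappa$ and $N_2$ is prime to $\kappa$. Finally choose a general form $H_\infty$ of degree $\delta\gg d$.

\smallskip
To each marked point attach $\ell_P(z)=t_P+t'_Pz^{\theta}$, where $\theta$ comes from its label. Let $t=(t_P,t_P')_P$ vary near $0$. Define
\begin{equation}\label{eq:family}
\begin{aligned}
\Psi_j&=G_j+\sum_{P\in C_j\text{ lower}}\ell_P(z)R_P+A_j,\\
\Phi_j&=\Psi_j^{n_j}+\sum_iH_{j,i}\Psi_j^{n_j-i}+z^{n_jm_j-e}\sum_{Q\text{ upper, of index }j}\ell_Q(z)R_Q,\\
f_t&=z^{d-68e}\,\Phi_1\Phi_2\Phi_3\Phi_4+H_\infty .
\end{aligned}
\end{equation}

\begin{defi}\label{def:f}
Fix a small $\varepsilon>0$. A marked point is \emph{active} if $\ell_P=\varepsilon z^\theta$, and \emph{smoothed} if $\ell_P=\varepsilon$. For $0\leq i\leq r$, let $f^{(i)}$ be the following member of~\eqref{eq:family}.
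\begin{itemize}
\item In the first $i$ packets, the active lower points are those with cusp $g_1$ on $C'$ and those with cusp $g_2$ on $C$.
\item In the other packets, they are those with cusp $g_1$ on $C$ and those with cusp $g_2$ on $C'$.
\item All other lower points are smoothed.
\item An upper point is active if its lower point is smoothed, and smoothed otherwise.
\end{itemize}
\end{defi}

\subsection{The sites}
Let $E_0=\PP^2$ be the exceptional divisor of the blow-up of the origin. The \emph{site} of a lower point is that point of $E_0$, in the chart $(X,Y,z)$. For an upper point $Q$ of index $j$, put $\omega=\Psi_j/z^{m_j}$. As $\partial G_j/\partial Y(Q)\neq0$, the functions $(X,\omega,z)$ form a chart of a further blow-up. The site of $Q$ is the point $(X_Q,0,0)$ of this chart.

\begin{lemma}\label{lem:normal}
At every site there are coordinates $(a,b,s)$, with $s=z$ and holomorphic in $t$, in which
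\begin{equation}\label{eq:normal}
f_t=v\,s^N\prod_{i=1}^M(w-\xi_i),\qquad w=g(a,b)+\ell(s).
\end{equation}
Here $v$ is a unit and $s^\kappa$ divides each $\xi_i$. At an upper site $(N,M)=(N_2,1)$. At a lower site $(N,M)=(d,34)$, and the indices form two groups, of sizes $n_j$ for the two indices $j$ of its curve. Up to a unit, $\xi_i-\xi_k$ is $s^{\kappa+\kappa_j}$ within group $j$, and $s^\kappa$ between the groups.
\end{lemma}

\begin{proof}
First omit $H_\infty$. By finite determinacy, a holomorphic family of terms in $(a,b)^{30}$ added to $g$ can be removed by a holomorphic family of coordinate changes. At a lower site this turns $z^{-e}(\Psi_j-A_j)$ into $w$. If $\omega_{j,k}(X,Y)$ are the roots of $P_j$, the $\xi_i$ are, up to terms coming from the last sum in $\Phi_j$, which only perturb these simple roots,
\[
-z^\kappa A_j(X,Y,1)+z^{\kappa+\kappa_j}\omega_{j,k}.
\]
The other two factors $\Phi$ are units times powers of $z$.

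At an upper site $Y-Y_Q\in(X-X_Q,z^\kappa)$, because $R_P(Q)=0$ for lower $P$. Therefore
\[
z^{-n_jm_j}\Phi_j\equiv\omega^p+\omega^{n_j}+(X-X_Q)^q+\ell_Q(z)\pmod{(X-X_Q)^{30},\ z^\kappa}.
\]
Finite determinacy turns this into $w-\xi_1$. The other three factors $\Phi$ are units times powers of $z$, and the total exponent is $d+34\kappa+n_j\kappa_j=N_2$.

Finally, the discriminant of $\prod(W-\xi_i)$ is a unit times a power of $s$. By Hensel's lemma, adding $H_\infty$ only changes the $\xi_i$ by multiples of a high power of $s$.
\end{proof}

Choose a smooth positive function $\|\cdot\|$ on $\CC^3\setminus0$ with $\|c\,\mathbf x\|=|c|\,\|\mathbf x\|$, equal to $|z|$ near the lines of the marked points. Let $S_\rho$ be its level $\rho$. Fix a small ball $B\subset\CC^2_{a,b}$. Each site gives a region
\[
U=\{|s|=\rho,\ (a,b)\in B\}\cong S^1\times B^4
\]
of $S_\rho$, and these regions are disjoint. Let $U_0$ be the closure of their complement.

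A function \emph{defines an open book} on a compact manifold if $0$ is a regular value and its argument is a submersion off the zero set, both on the manifold and on its boundary. By Ehresmann's theorem, a smooth family of such functions gives isotopic open books.

\begin{lemma}\label{lem:model}
For all small $\rho$ and $t$, $f_t$ defines an open book on $\partial U$. At an active or smoothed site, and for $\rho\ll\varepsilon$, it defines one on $U$. This is isotopic to the open book of
\begin{equation}\label{eq:model}
s^N\prod_{i=1}^M\bigl(w-\chi(|w|)\,\xi_i^0(s)\bigr).
\end{equation}
Here the $\xi_i^0$ are any fixed functions of $s$ with the orders of contact in Lemma~\ref{lem:normal}. The cut-off $\chi$ is $1$ on $[0,c/2]$ and $0$ on $[c,\infty)$, where $\rho^\kappa\ll c\ll\varepsilon\rho^{38}$.
\end{lemma}

\begin{proof}
Deform $v$ to $1$ and $\xi_i(a,b,s)$ to $\xi_i(0,0,s)$. Then deform the latter to $\xi_i^0$, which is possible because configuration spaces of $\CC$ are connected. All the functions in this deformation have the form~\eqref{eq:normal}, so it suffices to treat those.

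Let $\mathcal E$ be the Euler field with $\mathcal Eg=g$, and let $\eta=is\partial_s$. Where $|w|\geq|\ell|/2$ there are no zeros, and $\eta\log(w-\xi_k)=O(1)$.

Where $|w|\leq|\ell|/2$ we have $|g|\geq|\ell|/2\gg\rho^\kappa$. So $\mathcal E(w-\xi_i)\neq0$, and the disjoint sheets $w=\xi_i$ are smooth. At a given point choose $i$ minimizing $|w-\xi_i|$. Add to $\eta$ a bounded multiple of $\mathcal E$ so that $\eta(w-\xi_i)=0$. Then
\[
\eta(w-\xi_k)=\eta(\xi_i-\xi_k)=O(|\xi_i-\xi_k|)=O(|w-\xi_k|).
\]
In both regions $\eta\arg f_t=N+O(1)$, where for small $\rho$ the bound is independent of $d$. This is positive for large $d$.

On $\partial U$, use $\eta$ away from $g=0$. Near $g=0$ the map $g|_{\partial B}$ is a submersion, so the correction can be taken tangent to $\partial B$. This works for all small $t$.

Lastly, introduce the cut-off by a linear homotopy. Only the region $c/2\leq|w|\leq|\ell|/2$ needs a new argument. There we correct $\eta$ so that $\eta w=0$, and the same estimate holds.
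\end{proof}

\subsection{The complement of the sites}

\begin{prop}\label{prop:outside}
Away from the sites, the family $f_t$ has a simultaneous embedded resolution near $t=0$. For all small $\rho$ and $t$, it defines an open book on $U_0$, which is independent of $t$ up to an isotopy of $S_\rho$.
\end{prop}

\begin{proof}
Let $\fm$ be the maximal ideal of $0\in\CC^3$. On the blow-up of the origin, take $E_0$ and the strict transforms of $z=0$ and of the two surfaces $\Psi_j-A_j=0$. Away from the lower sites they form a normal crossing divisor relative to $t$. Now treat the following pairs of ideals and functions, one column at a time:
\[
\begin{array}{ccc}
(\Psi_j-A_j)+\fm^{e+\kappa}\quad&\quad\bigl((\Psi_j)+\fm^{m_j}\bigr)^{n_j}\quad&\quad(f_t-H_\infty)+\fm^{\delta}\\[2pt]
\Psi_j&\Phi_j&f_t
\end{array}
\]
At each stage the ideal is monomial with respect to the current divisor. Make it principal by blowing up strata over the origin. Then add the strict transform of the function to the divisor.

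For $t=0$ the function is a general member of a linear system generating the ideal. By Bertini's theorem its strict transform is transverse to all strata over the origin. The one exception is $\Phi_j$ over its own upper points, where the system has base points. There the strict transform meets the fiber in the roots of $\omega^{n_j}+\omega^p$. The non-zero roots are simple, so transversality holds at them, and $\omega=0$ is the site, which we remove. Transversality is open in $t$. This proves the first claim.

Consider a sequence $(\mathbf x_n,t_n)\to(0,0)$ with $\mathbf x_n$ in the sets $U_0$. By properness, a subsequence converges on the last model to a point not lying over a site. Take adapted coordinates $y_1,y_2,y_3$ there, with $y_1=0$ exceptional. Then $f_t$ is a unit times a monomial, and $\|\cdot\|$ is a smooth positive function times the modulus of a monomial. Both monomials involve $y_1$.

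The real fields $y_1\partial_{y_1}$ and $iy_1\partial_{y_1}$ show that $(\log\|\cdot\|,\arg f_t)$ is a submersion nearby. The first also shows that the smooth strict transform is transverse to the spheres. So the open book conditions hold on $U_0$ for all small $(\rho,t)$, the boundary being covered by Lemma~\ref{lem:model}. Ehresmann's theorem and isotopy extension finish the proof.
\end{proof}

It follows that each $f^{(i)}$ has an isolated singularity. Its open book on $S_\rho$ is Milnor's. To see this, apply the last computation, on an embedded resolution of $f^{(i)}$, to the convex combinations of $\|\cdot\|$ and the Euclidean norm.

\subsection{The link}\label{sec:link}
Let $F_g$ be the Milnor fiber of $g$, and $h$ its monodromy relative to the boundary. Put $H_g=H_1(F_g)$, with Seifert form $V$ and intersection form $J=V-V^T$. On $H_g$ we have $h^{pq}=1$. If $k$ is prime to $pq$, then $h^k$ has the same characteristic polynomial as $h$, with value $1$ at $1$. Thus
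\begin{equation}\label{eq:unit}
h^k-1\text{ is an automorphism of }H_g\text{ if }\gcd(k,pq)=1.
\end{equation}

Each component of $K\cap U$ fibers over the $s$-circle. It is the mapping torus of $h^\theta$ at an active site, and $F_g\times S^1$ at a smoothed site. We always use the trivialization of its boundary that extends over $|s|\leq\rho$.

At $t=0$, the balls of the sites cut out small discs in the normalization of $Z_j$. For each lower point $P\in C_j$ there is a set $L_j^-(P)$ of $n_j$ discs lying over $P$. There is also a set $L^+_j(P)$ of $n_j$ discs coming from the upper points attached to $(P,j)$.

Since $Z_j$ is irreducible, one disc $\Delta_j$ contains all these small discs. We choose it to avoid the other singular points of $Z_j$, and the points over $C\cap C'$, $A_1=A_2$ and $A_3=A_4$. Along the complement of the small discs in $\Delta_j$, the strict transform of $f_t=0$ is a smooth family of curves over the $(z,t)$-polydisc. We obtain the following description.

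\begin{lemma}\label{lem:link}
The link of $f^{(i)}$ contains disjoint submanifolds $K_1,\dots,K_4$ whose union contains every $K\cap U$. The manifold $K_j$ is obtained from $\Delta_j\times S^1$ by replacing each product of a small disc with $S^1$ by the corresponding mapping torus. The isotopy of Proposition~\ref{prop:outside} can be chosen to respect the product structure on $K_j\cap U_0$.\qed
\end{lemma}

\section{Local Seifert forms}\label{sec:local}

\subsection{Decomposition of the page}
We work in the model~\eqref{eq:model}. Let $D=\{|w|\leq c\}\subset\CC$. Over $S^1\times D$, the map $(s,w)$ is a bundle with fiber $F_g$, and the open book is pulled back from $S^1\times D$. Let $\Sigma$ be the page there. It has $M$ boundary circles $\partial_i\Sigma$ on the binding, each of degree $1$ over the $s$-circle. As $\gcd(N,M)=1$, it has one further boundary circle $\partial_0\Sigma$, of degree $\pm M$.

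Write $F\cap U=F^+\cup F^-$, where $F^+$ is the $F_g$-bundle over $\Sigma$ and
\[
F^-=\{|w|\geq c,\ s^Nw^M>0\}.
\]
Their intersection $F^0$ is the bundle over $\partial_0\Sigma$. Radial retraction in $w$ extends the bundle projection to a map $\pi:F\cap U\to\Sigma$.

\begin{lemma}\label{lem:basic}
The regions $U$ satisfy the hypothesis of Lemma~\ref{lem:split}. For $x\in H_2(F\cap U)$, the cycle $\beta(x)$, computed in $U$, has degree $0$ over the $s$-circle on each component of $K\cap U$.
\end{lemma}

\begin{proof}
The manifold $F\cap\partial U$ is the union of $\Sigma\times\partial F_g$ and the $N$-fold cyclic cover of the exterior of the $(p,q)$ torus knot. Since $\gcd(N,pq)=1$, this cover is a homology solid torus, and $\partial F_g$ bounds in it. So $\pi$ induces an isomorphism $H_1(F\cap\partial U)\to H_1(\Sigma)$. It factors through $H_1(F\cap U)$, which gives the injectivity.

In the complement of the $i$-th component of $K\cap U$, the cycle $x$ is homologous to the tube around the part of $\beta(x)$ on that component. Up to sign, the degree of this part is therefore the value on $x$ of the cup product of the classes of $\arg s$ and $\arg(w-\chi\xi^0_i)$. Both classes come from $\Sigma$ through $\pi$, and $H^2(\Sigma)=0$.
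\end{proof}

\subsection{Active sites}

\begin{prop}\label{prop:active}
At an active site, $\beta$ vanishes on $T(U)$. At an active upper site, $T(U)$ depends only on the label. For two active lower sites on the same curve, with labels $(g,1)$ and $(g,pq-1)$, the sum of the two forms $T(U)$ depends only on $g$. In particular it is the same for $C$ and $C'$.
\end{prop}

\begin{proof}
By~\eqref{eq:unit}, $H_1$ of the mapping torus of $h^\theta$ is detected by the degree over the circle. So the first claim follows from Lemma~\ref{lem:basic}. The second follows from Lemma~\ref{lem:model}. We prove the third in three steps.

\smallskip
\emph{Step 1. The module $R=H_2(F^+)$.}
We have $R=H_1(\Sigma;H_g)$, with holonomy $h^\theta$ along the $s$-circle. Put $\Lambda=\ZZ[\tau^{\pm1}]$, with $\tau$ acting as $\varphi$. Then $R=H_1(Y;H_g\otimes\Lambda)$, where $Y$ is the exterior of the closed braid $\{w=\xi_i^0(s)\}$ in $S^1\times D$.

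The orders of contact show that $Y$ is the union of three products $\Pi\times S^1$ along two tori, where each $\Pi$ is a disc with holes. Every circle factor has degree $1$ over the $s$-circle. The degrees of $\arg f$ are as follows.
\begin{itemize}
\item The first piece has two holes, of degrees the two group sizes $n_j$. Its circle factor has degree $d+34\kappa=N_1$.
\item The piece of group $j$ has $n_j$ holes, each of degree $1$. Its circle factor has degree $N_1+n_j\kappa_j=N_2$.
\end{itemize}
Put $\mathcal A_k=(H_g\otimes\Lambda)/(\tau^{N_k}h^\theta-1)$, a free abelian group of finite rank. The homology of a piece is $H_*(\Pi;\mathcal A_k)$.

If $n$ is prime to $pq$, then $\tau^n-1$ is invertible on $\mathcal A_k$. Indeed, $h^{\theta n}=1$ on its cokernel, which is therefore zero by~\eqref{eq:unit}. This applies to $n=1,11,17,23$. So the two tori are acyclic, and a piece with $m$ holes contributes $\mathcal A_k^{m-1}$. For both $C$ and $C'$ we obtain
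\begin{equation}\label{eq:R}
R\cong\mathcal A_1\oplus\mathcal A_2^{32}.
\end{equation}
In particular $1-\varphi$ is invertible on $R$.

\smallskip
\emph{Step 2. Splitting off $R$.}
The manifold $F^0$ is the mapping torus of $h^{\pm34\theta}$. By~\eqref{eq:unit}, $H_2(F^0)=0$, and $H_1(F^0)=\ZZ$ is detected by $\arg s$. Hence $H_2(F\cap U)=H_2(F^-)\oplus R$. The summands are orthogonal for the intersection form. By~\eqref{eq:S} and Step~1, they are orthogonal for $S$.

The coefficient system is acyclic on every component of $\partial\Sigma$. By Poincar\'e duality the intersection form on $R$ is unimodular, and so is $S$. Thus $T(U)=T^-\oplus R$, where $T^-$ is $H_2(F^-)$ modulo its radical. The submanifold $F^-\subset U$ depends only on the label, and hence so does $T^-$.

\smallskip
\emph{Step 3. The two values of $\theta$.}
Their holonomies on $H_g$ are $h$ and $h^{-1}$. Complex conjugation on $F_g$ conjugates $h$ to $h^{-1}$ and reverses $J$. It therefore identifies the two modules $R$ and reverses their intersection forms. By~\eqref{eq:S} it also reverses their Seifert forms. Their sum is thus $(R,S)\oplus(R,-S)$. By Lemma~\ref{lem:hyp}, this depends only on the module~\eqref{eq:R}.
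\end{proof}

\subsection{Smoothed sites}
The two torus knots have genus $12$ and determinant $1$, so both have Arf invariant $0$. Hence there is an isomorphism $H_{g_1}\to H_{g_2}$ preserving $J$ and the quadratic form $V(x,x)\bmod2$. It is induced by an orientation-preserving diffeomorphism $\psi:F_{g_1}\to F_{g_2}$. We also write $\psi$ for its inverse.

For the model $U$ of a smoothed site, let $U^*$ be the model with the same $N$ and $\xi_i^0$ but with the other cusp. Applying $\psi\times\mathrm{id}$ on each component maps the binding of $U$ to that of $U^*$.

\begin{prop}\label{prop:smoothed}
Let $U,U'$ be models of smoothed sites with the same $(N,M)$ and different cusps. There is an isometry
\[
A:T(U)\oplus T(U')\longrightarrow T(U^*)\oplus T(U'^*)
\]
such that $\beta A=(\psi\times\mathrm{id})_*\beta$.
\end{prop}

\begin{proof}
At a smoothed site $F^+=F_g\times\Sigma$, and $F^-$ is the $N$-fold cyclic cover of the exterior of $F_g$ in $B$. Let $u$ be the deck transformation of a meridian. The monodromy acts on $F^-$ by a power of $u$ depending only on $(N,M)$.

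The surface $F_g$ is isotopic to a Seifert surface pushed into $B$. Cutting along the trace of the push gives the standard description~\cite{Kau}
\[
H_2(F^-)=H_g\otimes\ZZ[u]/(u^N-1),\qquad\text{with Hermitian form }(1-u^{-1})(V-uV^T),
\]
up to universal conventions. The coordinates of a class are its intersections with the $N$ lifts of the trace. So for $c\in H_g$, the torus $c\times\partial_0\Sigma$ represents $(1+u+\dots+u^{N-1})c$. Since $H_1(F^0)$ injects into $H_1(F^+)$, the group $H_2(F\cap U)$ is the sum of $H_2(F^-)$ and $H_g\otimes H_1(\Sigma)$, amalgamated along these tori.

Define $A$ as $\psi\otimes\mathrm{id}$ on each group $H_g\otimes H_1(\Sigma)$. In both source and target, the sum of the two groups $H_2(F^-)$ is $(H_{g_1}\oplus H_{g_2})\otimes\ZZ[u]/(u^N-1)$. There define $A$ as the isometry $\Theta$ of Lemma~\ref{lem:mix}. The two definitions agree on the tori, because $\Theta$ specializes to $\psi$ at $u=1$. We get an isomorphism commuting with $\varphi$ and preserving the intersection form.

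For disjoint $1$-cycles $b,b'$ in $S^1\times D$, we have
\[
\lk(c\times b,\,c'\times b')=J(c,c')\,l(b,b'),
\]
with $l$ independent of the cusp. Indeed, move $b$ and $b'$ to multiples of two circles $S^1\times\{w\}$ and $S^1\times\{w'\}$. Each crossing changes the linking number by $\pm J(c,c')$. At the end it is $0$, since $c$ bounds in the $4$-ball away from $c'$.

So $A$ preserves $S$ on the groups $H_g\otimes H_1(\Sigma)$. Over $\QQ$, these groups and the image of $1-\varphi$ span everything, since the invariant classes of $H_2(F^-)$ are the tori above. By~\eqref{eq:S}, $A$ preserves $S$. It descends to the quotients by the radicals.

By Lemma~\ref{lem:basic}, the part of $\beta(x)$ on the $i$-th component of the binding lies in $H_g$. It is determined by its intersections with the tori $c\times\partial_i\Sigma$, which equal $\pm S(x,c\times\partial_i\Sigma)$. Both $A$ and $\psi\times\mathrm{id}$ send these tori to $\psi c\times\partial_i\Sigma$. The last claim follows.
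\end{proof}

\section{Topological type and spectrum}\label{sec:main}

\subsection{The topological type}

\begin{theorem}\label{thm:top}
The germs $f^{(0)},\dots,f^{(r)}$ have homeomorphic open books and the same embedded topological type.
\end{theorem}

\begin{proof}
It suffices to compare $f=f^{(i-1)}$ and $f'=f^{(i)}$. They differ in one packet and its upper points. Identify their open books on $U_0$ by Proposition~\ref{prop:outside}. We check the hypotheses of Proposition~\ref{prop:criterion}.

\smallskip
\emph{Step 1. The diffeomorphism of the links.}
On each curve, pair every lower point $P$ of the packet that is active for $f$ with one, $P^*$, that is smoothed for $f$. They have different cusps, and their states are exchanged for $f'$. Permute the small discs of $\Delta_j$ by bijections
\begin{align}
L_j^-(P)&\to L_j^+(P), & L_j^+(P^*)&\to L_j^-(P^*),\label{eq:perm1}\\
L_j^-(P^*)&\to L_j^-(P), & L_j^+(P)&\to L_j^+(P^*).\label{eq:perm2}
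\end{align}
For $L_j^-(P^*)\to L_j^-(P)$ use the numbering of the sheets in the model. Fix the discs of the other packets.

The maps~\eqref{eq:perm1} send active discs of $f$ to active discs of $f'$ with the same label. The maps~\eqref{eq:perm2} send smoothed discs of $f$ to smoothed discs of $f'$ with the other cusp.

Realize this permutation by a diffeomorphism of $\Delta_j$ fixing its boundary, and multiply by the identity of $S^1$. By Lemma~\ref{lem:link} it extends over the mapping tori. We use $\psi\times\mathrm{id}$ for~\eqref{eq:perm2}, and the identity for all other discs. Extending by the identity outside the $K_j$ gives an orientation-preserving diffeomorphism $\gamma:K\to K'$.

\smallskip
\emph{Step 2. Spin structures.}
By~\eqref{eq:unit}, $H_1(K)$ is generated by cycles outside the $K_j$ and cycles in the fibers $F_g$ of smoothed sites. The spin structures agree outside the $K_j$, where the pages are identified by an isotopy of the sphere.

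On a fiber $F_g$ of a smoothed site, the spin structure comes from $B$ and the normal framing given by $g$. Its quadratic form is $V(x,x)\bmod2$, which $\psi$ preserves. So the difference of the two spin structures, a class in $H^1(K;\ZZ/2)$, vanishes.

\smallskip
\emph{Step 3. The isometry.}
Decompose both Seifert forms by Lemmas~\ref{lem:split} and~\ref{lem:basic}. Let $A$ be the identity on $T(U_0)$ and on the sites of the other packets. The group $H_1(K\cap U_0)$ is generated by cycles outside the $K_j$ and the boundaries of the small discs. The latter bound in both links. Hence $\beta'A=\gamma_*\beta$ on $T(U_0)$, and this also holds on the unchanged sites.

In the packet that changes, both $f$ and $f'$ have $34$ active upper sites of each label. For each cusp, both have one pair of active lower sites as in Proposition~\ref{prop:active}. That proposition gives an isometry between the sums over the active sites, on which $\beta$ and $\beta'$ vanish.

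The smoothed sites of $f$ in this packet have one cusp on $C$ and the other on $C'$. On each curve there are two lower ones and $68$ upper ones. Pair those on $C$ with those on $C'$, lower with lower and upper with upper. By~\eqref{eq:perm2}, $\gamma$ maps the binding of each model $U$ to that of $U^*$ by $\psi\times\mathrm{id}$. Proposition~\ref{prop:smoothed} defines $A$ on each pair, with $\beta'A=\gamma_*\beta$.
\end{proof}

\subsection{The spectrum}
Put $m=35N_1$. Choose $k$ prime to $m$ with
\[
\frac1{23}<\alpha:=\frac km<\frac1{17},
\]
and let $\lambda=\exp(2\pi i\alpha)$. A divisor $E$ can contribute to $h^{2,0}_\lambda$ only if $m$ divides $N_E$.

\begin{theorem}\label{thm:sp}
We have $h^{2,0}_\lambda(f^{(i)})=h^{2,0}_\lambda(f^{(0)})+i$. The same relation holds for the multiplicity of $\alpha$ in the spectrum.
\end{theorem}

\begin{proof}
The Seifert forms are isometric, so the second claim follows from the first by~\S\ref{sec:hodge}. We sort the terms of~\eqref{eq:h20} by the centers of the divisors.

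\smallskip
\emph{Step 1. Divisors not centered at an active site.}
The divisor $E_0$ has multiplicity $d$. At a general point of a curve $E_0\cap\{\Psi_j=0\}$, the transversal type of $f_t$ is $s^d\prod(w-\xi_i)$. Its rupture components have multiplicities $N_1$ and $N_2$. The other divisors over this curve have ruled covers. None of these divisors contributes at $\lambda$.

The remaining divisors of the resolution in Proposition~\ref{prop:outside} lie over the line $z=0$ or over points of $E_0$. They are compact, and they vary smoothly with $t$ together with their normal crossing branch loci. Their contribution is independent of $t$.

Now consider a point of $\{s=0\}$ in the ball of a site, other than the center of an active site. There either $w\neq0$, or $(w,s)$ is part of a coordinate system. By~\eqref{eq:normal}, $f_t$ is resolved near this point by the divisors over the curve already considered. No new term appears.

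\smallskip
\emph{Step 2. Divisors centered at an active site.}
Take a toric embedded resolution of $w=a^p+b^q+\varepsilon s^\theta$ that is an isomorphism outside the origin. Locally $w=\mathfrak n w'$, where $w'$ defines the strict transform and the monomial $\mathfrak n$ divides $s^\theta$. Since $\kappa>\theta$, the initial form of $f_t$ along a toric divisor is a constant times that of $s^Nw^M$.

Thus the toric contribution depends only on the label and on whether the site is lower or upper. Its total is independent of $i$. At an upper site this resolves $f_t$.

At a lower site it remains to separate the sheets $w'=\xi_i/\mathfrak n$. First make $(w',s^\kappa/\mathfrak n)$ principal. Then, for one index $i$ in each group $j$, make $(w-\xi_i,s^{\kappa+\kappa_j})$ principal. Both are monomial blow-ups, and they give normal crossings.

Along a new divisor the initial form is a monomial unless
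\[
\ord w=\kappa\ord s\qquad\text{or}\qquad\ord(w-\xi_i)=(\kappa+\kappa_j)\ord s.
\]
Moreover, all exceptional strata of $w'=0$ are points or subtorus orbits, except the curve of the compact face of the Newton polyhedron. Over those points and orbits the covers carry an action of $\CC^*$, so they are ruled.

This leaves three divisors, on which $(a,b,s)$ have orders $(q\theta,p\theta,pq)$. Their multiplicities are $pqN_1$, $pqN_2$ and $pqN_2$. Since $N_1\nmid N_2$, only the first can be divisible by $m$, and only for the cusp $g_1$.

\smallskip
\emph{Step 3. A quotient of a product of curves.}
Let $(n,n')$ be the group sizes at an active lower site with cusp $g_1$. For the divisor just found, put $\omega=w/s^\kappa$. Up to a constant, $\tilde E$ is birational to
\[
a^5+b^7+\varepsilon s^\theta=0,\qquad s^{N_1}(\omega-c_1)^n(\omega-c_2)^{n'}=1,
\]
with $c_1\neq c_2$. Substitute $(a,b,s)=(\sigma^{7\theta}a_0,\sigma^{5\theta}b_0,\sigma^{35})$. This presents $\tilde E$ birationally as $(C_0\times\Gamma)/\mu_{35}$, where
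\[
C_0:\ a_0^5+b_0^7+\varepsilon=0,\qquad \Gamma:\ \sigma^m(\omega-c_1)^n(\omega-c_2)^{n'}=1.
\]
The action is $\zeta\cdot(a_0,b_0,\sigma)=(\zeta^{-7\theta}a_0,\zeta^{-5\theta}b_0,\zeta\sigma)$, and the monodromy multiplies $\sigma$ by $\exp(2\pi i/m)$. Hence
\[
H^{2,0}(\tilde E)_\lambda=\bigl(H^{1,0}(C_0)\otimes H^{1,0}(\Gamma)_\lambda\bigr)^{\mu_{35}}.
\]

A basis of $H^{1,0}(C_0)$ is given by $a_0^{l-1}b_0^{l'-7}da_0$, with $l,l'\geq1$ and $7l+5l'<35$. The twelve numbers $7l+5l'$ contain exactly one member of each pair of opposite units modulo $35$. So exactly one of $\theta=1$ and $\theta=34$ solves $\theta(7l+5l')\equiv k\pmod{35}$, and it does so once. The two active lower sites with cusp $g_1$ in a packet therefore contribute $\dim H^{1,0}(\Gamma)_\lambda$ in total.

An eigenform on $\Gamma$ that is regular over $\omega\neq\infty$ is a polynomial multiple of
\[
(\omega-c_1)^{-\{n\alpha\}}(\omega-c_2)^{-\{n'\alpha\}}d\omega,
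\]
where braces denote fractional parts. Regularity at infinity shows that $\dim H^{1,0}(\Gamma)_\lambda$ is $1$ if $\{n\alpha\}+\{n'\alpha\}>1$, and $0$ otherwise. For our $\alpha$,
\[
\{11\alpha\}+\{23\alpha\}=34\alpha-1<1,\qquad \{17\alpha\}+\{17\alpha\}=34\alpha>1 .
\]
So a packet contributes $1$ if its cusps $g_1$ are active on $C'$, and $0$ if they are active on $C$. By Definition~\ref{def:f}, the total for $f^{(i)}$ is $i$.
\end{proof}

\section{Applications}\label{sec:app}

Theorem~\ref{thm:main} shows that N\'emethi's theorem is sharp for surfaces, even when the real Seifert form is replaced by the whole open book.

\begin{cor}
For isolated surface singularities in $\CC^3$, the function $\lambda\mapsto h^{p,q}_\lambda$ is an invariant of the oriented embedded topological type if and only if $(p,q)\notin\{(2,0),(0,2)\}$.
\end{cor}

\begin{proof}
One direction was recalled in~\S\ref{sec:hodge}. The other follows from Theorems~\ref{thm:top} and~\ref{thm:sp} and the symmetry $h^{0,2}_{\bar\lambda}=h^{2,0}_\lambda$.
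\end{proof}

Topological triviality of $\mu$-constant families of surfaces has been announced in~\cite{O2}. The first statement below concerns the converse.

\begin{cor}
There is no bound on the number of $\mu$-constant deformation classes within an embedded topological type of isolated surface singularities in $\CC^3$. Moreover, this type does not determine the colengths of the multiplier ideals $\mathcal J(f^c)$, $0<c<1$.
\end{cor}

\begin{proof}
The spectrum is constant in $\mu$-constant families~\cite{Va}. For $0<\alpha<1$, the multiplicity of $\alpha$ in it is $\dim\mathcal J(f^{\alpha-\epsilon})/\mathcal J(f^\alpha)$ for small $\epsilon>0$~\cite{Bu}.
\end{proof}

\begin{remark}
All the $f^{(i)}$ have multiplicity $d$, so Zariski's multiplicity question in $\CC^3$ is left open. We make no claim that the log canonical thresholds differ, or that the links are smoothly isotopic.
\end{remark}

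\appendix

\section{Two lemmas on bilinear forms}

\begin{lemma}\label{lem:hyp}
Let $S$ be a unimodular form on a lattice $R$, and let $\varphi$ be an isometry with $S(x,y)=-S(y,\varphi x)$. If $1-\varphi$ is invertible, then $(R,S)\oplus(R,-S)$ depends only on the $\ZZ[\varphi^{\pm1}]$-module $R$.
\end{lemma}

\begin{proof}
The sublattices $L=\{(x,x)\}$ and $L'=\{(x,\varphi x)\}$ are isotropic. They are complementary because $1-\varphi$ is invertible. By unimodularity, pairing on the left identifies $L'$ with $L^*$. On $L\oplus L^*\cong R\oplus R^*$ the form becomes
\[
((x,\xi),(y,\eta))\longmapsto\xi(y)-\eta(\varphi x).\qedhere
\]
\end{proof}

The second lemma uses a theorem of Janssen~\cite{Ja}, in the form given in~\cite{Be}. Let $H$ be a unimodular symplectic lattice, and let $\mathcal D\subset H$ be a generating set that is one orbit of the group generated by its transvections. Suppose that $\mathcal D$ contains six vectors with intersection diagram $E_6$, and that a quadratic refinement modulo $2$ of the symplectic form equals $1$ on $\mathcal D$. Then this group is the full stabilizer of the quadratic form in $\mathrm{Sp}(H)$.

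\begin{lemma}\label{lem:mix}
Let $H=H_{g_1}\oplus H_{g_2}$, with the sum $V$ of the two Seifert forms. The form $\mathcal B(x,y)=x^T(V-uV^T)\bar y$ on $H\otimes\ZZ[u^{\pm1}]$, where $\bar u=u^{-1}$, has a linear isometry $\Theta$ that specializes at $u=1$ to $(x_1,x_2)\mapsto(\psi x_2,\psi x_1)$.
\end{lemma}

\begin{proof}
Normalize signs so that $V(c,c)=-1$ for vanishing cycles. For any $c\in H$ with $V(c,c)=-1$, put
\[
\Theta_c(x)=x+\mathcal B(x,c)\,c .
\]
This is a twisted Picard--Lefschetz transformation as in~\cite{Gi}. The identities $\mathcal B(c,c)=u-1$ and $\mathcal B(c,y)=-u\,\overline{\mathcal B(y,c)}$ show that it preserves $\mathcal B$. It has determinant $u$, and at $u=1$ it is the transvection along $c$. The required map preserves $J$ and $V(x,x)\bmod2$. So it suffices to show that these transvections generate the stabilizer of this quadratic form.

The vanishing cycles of each $g_i$ generate $H_{g_i}$ and form one orbit of its monodromy group~\cite{Eb}. The germ $g_2$ deforms to $E_{12}$. Hence it has a distinguished basis whose diagram contains the tree $T_{2,3,7}$~\cite{Ga}, and in particular $E_6$.

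Let $c_2$ be the last vertex of the long arm of this tree. The other nine vertices form the affine diagram $\tilde E_8$. Its null root $v$ satisfies $V(v,v)=0$ and $J(v,c_2)=\pm1$. Choose vanishing cycles $c_1,c_1'$ of $g_1$ with $J(c_1,c_1')=1$. Then $c=c_1+v$ satisfies
\[
V(c,c)=-1,\qquad J(c,c_1')=1,\qquad J(c,c_2)=\pm1 .
\]
Two vectors with intersection number $\pm1$ lie in one orbit of the group generated by their transvections. So $c$ and the vanishing cycles of both cusps lie in one orbit of the group generated by all their transvections. Janssen's theorem applies to this orbit.
\end{proof}

\end{document}
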